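\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Morse theory for Ginzburg--Landau vortices]
{Morse theory for Ginzburg--Landau vortices of both signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a smooth bounded simply connected planar domain, and let
$g:\partial\Omega\to S^1$ have degree $d\geq1$. We compare the sublevel sets of
the Ginzburg--Landau energy with spaces of divisors, and prove that for small
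$\ve$ the Dirichlet problem has at least
$\frac12\big((1+\sqrt2)^d+(1-\sqrt2)^d\big)$ solutions, counted with
multiplicity. For generic $(\Omega,g)$ and all small $\ve$ outside a discrete
set, there are at least this many distinct solutions.
\end{abstract}
\maketitle

\section{Introduction}

A rational function $\Psi$ determines a circle-valued map $\Psi/|\Psi|$, with a
vortex at each zero and each pole. Such maps model the states of moderate energy
in Ginzburg--Landau theory, so the topology of spaces of rational functions
should force the existence of critical points. This idea has been carried out
for polynomials with simple roots. Here we allow poles and multiple points as
well.

Let $\Omega\subset\cc$ be a smooth bounded simply connected domain and
$g:\partial\Omega\to S^1$ a smooth map of degree $d\geq1$. We call $(\Omega,g)$
a {\it datum}. The solutions of
\begin{equation}\label{f:gl}
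-\Delta u=\ve^{-2}(1-|u|^2)u\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega
\end{equation}
are the critical points of the energy
$$
E_\ve(u)=\int_\Omega\frac{|\nabla u|^2}{2}+\frac{(1-|u|^2)^2}{4\ve^2}
$$
on $X=\{u\in H^1(\Omega,\cc)\mid u=g\text{ on }\partial\Omega\}$. We prove that
for small $\ve$ their number, counted with multiplicity, is at least exponential
in $d$, and that for generic data the same is true of the number of distinct
solutions.

The behaviour of solutions as $\ve\to0$ was described in \cite{BBH} and
\cite{CM}. Solutions can be built from suitable critical points of the
renormalized energy (see \cite{Lin}, \cite{DKM}). When $\Omega$ is the disc and
$g=z^d$, the circle symmetry yields quadratically many orbits of solutions
\cite{ABsym}. For an arbitrary datum with $d\geq2$, L.~Almeida and F.~Bethuel
\cite{AB} found three solutions, by comparing a low sublevel set of $E_\ve$ with
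the configuration space of $d$ points. F.~Zhou and Q.~Zhou \cite{ZZ} raised the
number to $d+1$, which is the best published general bound that we know.
Counting with multiplicity, the homology of this configuration space can give
more, but it is small: its dimension mod $2$ is the number of partitions of $d$
into powers of two \cite{Fuks}, which is $\exp O(\log^2d)$.

In his ICM address \cite{Bethuel}, Bethuel conjectured that the number of
solutions is much higher than $d+1$. He suggested taking into account vortices
of opposite signs and their annihilation, as in the spaces of D.~McDuff
\cite{McDuff}. We follow this suggestion, with one addition: vortices of the
same sign may also merge, at the following price.

\begin{defi}
A {\it divisor} is a finite sum $\nu=\sum d_i\delta_{a_i}$, with distinct
$a_i\in\cc$ and $d_i\in\zz$. Its {\it degree} is $\sum d_i$, its {\it mass} is
$\sum|d_i|$, and its {\it weight} is $w(\nu)=\sum d_i^2$.
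\end{defi}

We show that the filtration of $X$ by energy has at least as much homology as
the filtration of divisors by weight. The latter is estimated through the real
divisors, whose Euler characteristics are given by a factorization of the Jacobi
theta function.

\section{Main results}

Homology is taken with rational coefficients. Put $\ell=|\log\ve|$ and
$$
X^a=\{u\in X\mid E_\ve(u)\leq\pi a\ell\}.
$$
We assume that $0\in\Omega$, and fix a closed disc $\mathbf D$ centred at $0$
which contains the $3$-neighbourhood of $\Omega$. Let $D_k^N$ be the set of
divisors in $\mathbf D$ of degree $k$ and weight at most $N$, with the weak
topology of measures. Let $R_k^N\subset D_k^N$ be the subset fixed by complex
conjugation.

\begin{theo}\label{t:compare}
Let $N=d+2q$ with $q\geq0$, and let $0<\eta\leq1/2$. For all sufficiently small
$\ve$,
$$
\dim H_*(X^{N+\eta},X^{N-\eta})\geq\dim H_*(D_d^N,D_d^{N-1}).
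$$
\end{theo}

To state the next theorem we define polynomials $b_d(t)=\sum_qb_{d,q}t^q$ by
\begin{equation}\label{f:pell}
b_0=b_1=1,\qquad b_{d+1}=(1+t^d)\,b_d+t^{d-1}\,b_{d-1}\quad(d\geq1).
\end{equation}
They are $q$-analogues of Pell numbers, of the kind studied in \cite{SantosSills}.
For instance,
\begin{gather*}
b_2=2+t,\qquad b_3=2+2t+2t^2+t^3,\\
b_4=2+2t+4t^2+4t^3+2t^4+2t^5+t^6.
\end{gather*}
By induction, $b_d$ has degree $\binom d2$ and positive coefficients,
$b_d(-1)=1$, and
$$
b_d(1)=P_d:=\tfrac12\big((1+\sqrt2)^d+(1-\sqrt2)^d\big).
$$
The numbers $P_1,P_2,\dots$ are $1,3,7,17,41,99,\dots$

\begin{theo}\label{t:euler}
For $N=d+2q$ we have $\chi(R_d^N)-\chi(R_d^{N-1})=(-1)^qb_{d,q}$, and
$\dim H_*(D_d^N,D_d^{N-1})\geq b_{d,q}$.
\end{theo}

The {\it multiplicity} of an isolated solution $u$ is the total dimension of its
critical groups $H_*(Y,Y\setminus\{u\})$, where $Y=\{E_\ve\leq E_\ve(u)\}$. A
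solution is {\it non-degenerate} if the Hessian of $E_\ve$ at $u$ has no kernel;
its multiplicity is then $1$.

We parametrize data by pairs $(\gamma,g\circ\gamma)$, where
$\gamma:S^1\to\cc$ is a positively oriented smooth embedding with image
$\partial\Omega$. With the $C^\infty$ topology these pairs form a Baire space.

\begin{theo}\label{t:main}
Let $(\Omega,g)$ be a datum of degree $d\geq1$, and let $0<\eta\leq1/2$.

1) For every sufficiently small $\ve$, either \eqref{f:gl} has infinitely many
solutions, or it has at least $P_d$ solutions counted with multiplicity. In the
second case, for each $q$, at least $b_{d,q}$ of them satisfy
$$
\big|E_\ve(u)-\pi(d+2q)\ell\big|\leq\pi\eta\ell .
$$

2) For a residual set of data there is a closed discrete set
$\mathcal S\subset(0,\infty)$ such that all solutions are non-degenerate when
$\ve\notin\mathcal S$. For such data, \eqref{f:gl} has at least $P_d$ distinct
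solutions for every sufficiently small $\ve\notin\mathcal S$.
\end{theo}

\section{The energy at small scales}\label{s:scales}

This section contains the analytic tools. Here and in Section \ref{s:sublevel}
we fix the datum, $N=d+2q$, $\eta$, and $\delta>0$ with $2\delta(N+1)<\eta$.
Constants may depend on these choices but not on $\ve$, which is always assumed
small enough.

Extend $g$ to a smooth $S^1$-valued map on $\mathbf D\setminus\Omega$, and extend
every $u\in X$ by this map. This adds a constant to the energy. Put
$$
j(u)=\operatorname{Im}(\bar u\nabla u),\qquad
Ju=\det\nabla u=\tfrac12\operatorname{curl}j(u).
$$
The Jacobian $Ju$ is supported in $\overline\Omega$, has integral $\pi d$, and
depends continuously on $u$ as an element of $L^1$. For a compactly supported
signed measure $m$ with $m(\cc)=0$, let $\|m\|$ be the supremum of
$\int\zeta\,dm$ over all $1$-Lipschitz functions $\zeta$.

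We need the following form of the ball construction of R.~Jerrard \cite{Jerrard}
and E.~Sandier \cite{Sandier}. It is contained in \cite[Theorem 4.1]{SS}, with
$\alpha=r=1/2$ and no magnetic field.

\begin{theo}\label{t:balls}
There are universal constants $\ve_1,C_1>0$ with the following property. Let
$U\subset\cc$ be open, let $\ve<\ve_1$, and let $v:U\to\cc$ be smooth, with
energy $E_\ve(v;U)\leq\ve^{-1/2}$. Let $U_\ve$ be the set of points of $U$ at
distance more than $\ve$ from $\partial U$. Then $\{z\in U_\ve\mid|v(z)|\leq1/2\}$
is covered by finitely many disjoint closed discs of total radius $1/2$. The
degrees $d_i$ of $v$ on the boundaries of those discs which lie in $U_\ve$
satisfy $\sum|d_i|\leq C_1E_\ve(v;U)/|\log\ve|$.
\end{theo}

The next lemma is a variant of the Jacobian estimate of \cite{JS}.

\begin{lemm}\label{l:jacobian}
There is $M\geq N$ such that for every $u\in X^{N+1}$ there is a divisor $\nu$ of
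degree $d$ and mass at most $M$, supported within distance $1$ of $\Omega$, with
\begin{equation}\label{f:approx}
\|Ju/\pi-\nu\|<\ve^{1-\delta}.
\end{equation}
\end{lemm}

\begin{proof}
Put $\lambda=\ve^{1-\delta/2}$. By density it suffices to obtain the bound
$C\lambda\ell$ for maps $u$ which are smooth on $\mathbf D$ and have energy
$O(\ell)$. Apply Theorem \ref{t:balls} to $v(z)=u(\lambda z)$ with the parameter
$\ve/\lambda=\ve^{\delta/2}$, scale back, and keep the discs which meet $\Omega$.
We obtain disjoint discs $B_i$, with centres $a_i$ and total radius at most
$\lambda$, which cover $\{|u|\leq1/2\}$ and have $\sum|d_i|\leq C/\delta$. Put
$\nu=\sum d_i\delta_{a_i}$.

Let $\tilde u=u/\max(|u|,1/2)$. Then
$|j(u)-j(\tilde u)|\leq2\big|1-|u|^2\big||\nabla u|$, so that
$\|Ju-J\tilde u\|\leq C\ve\ell$. The function $J\tilde u$ vanishes outside the
discs, is bounded by $C|\nabla u|^2$, and has integral $\pi d_i$ over $B_i$.
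Hence $\nu$ has degree $d$, and $\|J\tilde u-\pi\nu\|\leq C\lambda\ell$.
\end{proof}

The energy of a divisor is the integral of its weight over all scales; compare
the formula for the energy density in \cite[\S1.3]{PS}. For
$\nu=\sum d_i\delta_{a_i}$ and $0<s<1$ put
$$
S_\nu(r)=\sum_{|a_i-a_j|<r}d_id_j,\qquad
W_s(\nu)=\int_s^1S_\nu(r)\,\frac{dr}r,
$$
where the sum is over ordered pairs, including $i=j$. Put also
$$
\zeta_{\nu,s}(z)=\sum_id_i\log^+\frac2{\max(|z-a_i|,s)}.
$$
If the mass of $\nu$ is at most $M$, then
\begin{equation}\label{f:green}
\int\zeta_{\nu,s}\,d\nu=W_s(\nu)+O(1),\qquad
\int_\cc|\nabla\zeta_{\nu,s}|^2=2\pi W_s(\nu)+O(1),
\end{equation}
uniformly in $s$ and $\nu$. Indeed,
$W_s(\nu)=\sum d_id_j\log^+(1/\max(|a_i-a_j|,s))$, which gives the first formula.
For the second, note that $-\Delta\zeta_{\nu,s}/2\pi$ is the sum over $i$ of
$d_i$ times the difference of the uniform probability measures on the circles
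$|z-a_i|=s$ and $|z-a_i|=2$. On the small circle $\max(|z-a_j|,s)$ is within a
factor $2$ of $\max(|a_i-a_j|,s)$. On the large circle the mean of each summand
of $\zeta_{\nu,s}$ is bounded.

\begin{prop}\label{p:scale}
Fix $M'$, and let $n$ be $N-1$ or $N$. Let $u\in X^{n+1-\eta}$, let $\nu$ be any
divisor with the properties listed in Lemma \ref{l:jacobian}, and let
$Z\supset\supp\nu$ be a set of at most $M'$ points. Then there are
$r\geq\ve^{1-2\delta}$ and $A\subset Z$ such that

1) distinct points of $A$ are at distance more than $10r$;

2) the open discs $B(a,r)$, $a\in A$, cover $Z$;

3) $\sum_{a\in A}\nu(B(a,r))^2\leq n$.
\end{prop}

\begin{proof}
Let $s=\ve^{1-2\delta}$ and $\zeta=\zeta_{\nu,s}$. The function $\zeta$ is
supported in $\mathbf D$ and is $M/s$-Lipschitz. By \eqref{f:approx},
\eqref{f:green} and integration by parts,
$$
2\pi W_s(\nu)\leq2\int\zeta\,Ju+C
\leq\frac12\int_{\mathbf D}|\nabla u|^2+\frac12\int_{\mathbf D}|u|^2|\nabla\zeta|^2+C.
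$$
By the Cauchy--Schwarz inequality,
$\int\big|1-|u|^2\big||\nabla\zeta|^2\leq C\ve\sqrt\ell/s\leq C$. Using
\eqref{f:green} again, we get
$$
\pi W_s(\nu)\leq E_\ve(u)+C\leq\pi(n+1-\eta)\ell+C.
$$

Call $r\in[s,1]$ {\it separating} if no two points of $Z$ are at a distance
belonging to $[r,10r]$. The other values of $r$ form a set of bounded measure for
$dr/r$, and $|S_\nu|\leq M^2$ there. If $S_\nu(r)\geq n+1$ for all separating
$r$, then $W_s(\nu)\geq(n+1)(1-2\delta)\ell-C$, contrary to the choice of
$\delta$. So $S_\nu(r)\leq n$ for some separating $r$. For this $r$ the relation
$|z-z'|<r$ is an equivalence relation on $Z$. Let $A$ contain one point of each
class. Then 1) and 2) hold, and the sum in 3) equals $S_\nu(r)$.
\end{proof}

\section{The homology of the sublevel sets}\label{s:sublevel}

We now prove Theorem \ref{t:compare}. We first construct a finite complex which
carries the homology of the divisors and map it to $X$. Then we show that the
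divisors can be recovered, up to homotopy, along any family in $X$.

Let $\PP_{p,q}\cong\cc^{p+q}$ be the space of pairs $(P,Q)$ of monic polynomials
of degrees $p$ and $q$, and let $\PP^\rr_{p,q}$ consist of the real pairs. Give a
pair the weight of the divisor of $P/Q$. For any set $Y$ with a weight function
we write $Y^n=\{w\leq n\}$.

\begin{lemm}\label{l:vietoris}
The sets $D_k^n$ and $R_k^n$ are semialgebraic. Let $p-q=k$ and $p+q\geq n$. Then
$\PP_{p,q}^n$ deformation retracts onto its subset of pairs with roots in
$\mathbf D$, and the divisor map from this subset to $D_k^n$ induces an
isomorphism in homology. The same holds for $(\PP^\rr_{p,q})^n$ and $R_k^n$.
\end{lemm}

\begin{proof}
The retraction is given by a dilation of the roots. Pairs with roots in
$\mathbf D$ form a compact semialgebraic set. By the Vandermonde determinant, the
divisor $\nu$ of such a pair is determined by the moments $\int z^i\,d\nu$,
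$1\leq i\leq2(p+q)$, and these are polynomials in the coefficients of $P$ and
$Q$. So the divisor map is a closed semialgebraic map. Its image contains
$D_k^n$, since the mass of a divisor does not exceed its weight.

A fibre consists of the possible common factors of $P$ and $Q$, that is, of all
monic polynomials of a certain degree with roots in $\mathbf D$. It is
contractible, also in the real case. Semialgebraic sets are locally contractible,
so the Vietoris--Begle theorem applies to singular homology.
\end{proof}

We shall use the following standard fact several times.

\smallskip
$(*)$ {\it If $Y$ is a union of open cells of a finite polytopal complex, then
$Y$ deformation retracts onto the subcomplex of the barycentric subdivision
spanned by the barycentres of these cells.}
\smallskip

\noindent The retraction decreases linearly to zero the barycentric coordinates
at all other barycentres, and renormalizes. It preserves each open cell of $Y$.

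Put $p=d+q$, so that $p+q=N$. For $x\in\cc^N$ let
$$
\Psi_x(z)=\frac{(z-x_1)\cdots(z-x_p)}{(z-x_{p+1})\cdots(z-x_N)},\qquad
\omega_x=\frac{\Psi_x}{|\Psi_x|}.
$$
Let $\mu_x$ be the divisor of $\Psi_x$, and $w(x)=w(\mu_x)$. Choose $R\leq1/2$
with $\{|z|\leq2R\}\subset\Omega$. Choose a cube $T\subset\cc^N$ centred at $0$,
so small that all $|x_\alpha|\leq R/2$ and $|e^{-id\theta}\omega_x-1|\leq1/4$ for
$x\in T$ and $z=|z|e^{i\theta}$, $|z|\geq R$.

Triangulate $T$ linearly so that each diagonal $\{x_\alpha=x_\beta\}$ is a
subcomplex. Then $w$ is constant on open simplices. Let $K^n\subset T^n$ be the
subcomplex of the barycentric subdivision spanned by the barycentres of weight at
most $n$. The map
\begin{equation}\label{f:onto}
\mu_*:H_*(K^N,K^{N-1})\to H_*(D_d^N,D_d^{N-1})\quad\text{is surjective.}
\end{equation}
Indeed, by $(*)$ and a dilation, $K^n$ is a deformation retract of
$\{x\in\cc^N\mid w(x)\leq n\}$. The passage to the quotient $\PP_{p,q}$ by a
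finite group is surjective in rational homology, and Lemma \ref{l:vietoris} does
the rest.

\begin{lemm}\label{l:pl}
For $x\in K^n$ we have $W_\ve(\mu_x)\leq n\ell+C$.
\end{lemm}

\begin{proof}
Write $x=\sum_{i=0}^k\lambda_ic_i$, where $c_0,\dots,c_k$ are the barycentres of
an increasing flag of simplices and $w(c_i)\leq n$. Put
$\Lambda_i=\lambda_i+\dots+\lambda_k$ and $\Lambda_{k+1}=0$. For each pair
$\alpha,\beta$ there is an index $m=m(\alpha,\beta)$ such that $c_i$ lies on the
diagonal $\{x_\alpha=x_\beta\}$ exactly when $i<m$. The simplex spanned by
$c_m,\dots,c_k$ misses this diagonal. There are finitely many flags, so by
compactness
$$
C^{-1}\Lambda_m\leq|x_\alpha-x_\beta|\leq C\Lambda_m .
$$
Suppose that $r<1$ is not within a factor $C$ of any $\Lambda_i$, and let $i$ be
the largest index with $\Lambda_i>r$. Then $|x_\alpha-x_\beta|<r$ if and only if
$c_i$ lies on the corresponding diagonal. Hence $S_{\mu_x}(r)=w(c_i)\leq n$. The
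excluded values of $r$ have bounded measure for $dr/r$.
\end{proof}

Let $U_x$ be the convolution of $\omega_x$ with a smooth radial mollifier at
scale $\ve$. Define $\Gamma(x)\in X$ to be $U_x$ on $\{|z|\leq R\}$, and
$$
e^{id\theta}\exp\big((2-|z|/R)\operatorname{Log}(e^{-id\theta}U_x)\big)
$$
on $\{R\leq|z|\leq2R\}$. On the rest of $\Omega$ let it be a fixed smooth
$S^1$-valued map with boundary values $e^{id\theta}$ and $g$. The map
$\Gamma:T\to X$ is continuous, since $\omega_x$ depends continuously on $x$ in
$L^1_{\rm loc}$.

\begin{lemm}\label{l:upper}
For $x\in K^n$ we have $E_\ve(\Gamma(x))\leq\pi n\ell+C$ and
$\|J\Gamma(x)/\pi-\mu_x\|\leq C\ve$.
\end{lemm}

\begin{proof}
Let $\rho(z)=\min_\alpha|z-x_\alpha|$. We have $|U_x|\leq1$ and
$|\nabla U_x|\leq C/\ve$ everywhere. The derivatives of $\omega_x$ of order $k$
are $O(\rho^{-k})$ and the mollifier is radial, so on $\{\rho\geq2\ve\}$
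\begin{equation}\label{f:moll}
|U_x-\omega_x|\leq C\ve^2/\rho^2,\qquad
|\nabla U_x-\nabla\omega_x|\leq C\ve^2/\rho^3 .
\end{equation}
The regions $\{\rho\leq2\ve\}$ and $\{|z|\geq R\}$ therefore carry bounded
energy. Elsewhere $|\nabla\omega_x|=|\Psi_x'/\Psi_x|=|\nabla\zeta_{\mu_x,\ve}|$,
and the energy density is at most
$\frac12|\nabla\zeta_{\mu_x,\ve}|^2+C\ve^2/\rho^4$. The first inequality follows
from \eqref{f:green} and Lemma \ref{l:pl}.

Define $\Gamma_0(x)$ in the same way as $\Gamma(x)$, with $\omega_x$ in place of
$U_x$. Then $\operatorname{curl}j(\Gamma_0(x))=2\pi\mu_x$. The above bounds give
$\|j(\Gamma(x))-j(\Gamma_0(x))\|_{L^1}\leq C\ve$, and the second inequality
follows.
\end{proof}

Thus $\Gamma$ maps $(K^N,K^{N-1})$ to $(X^{N+\eta},X^{N-\eta})$.

\begin{prop}\label{p:recover}
Let $(\Sigma,\Sigma')$ be a finite CW pair of dimension at most $2N+1$ containing
$(K^N,K^{N-1})$, and let $f:(\Sigma,\Sigma')\to(X^{N+\eta},X^{N-\eta})$ extend
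$\Gamma$. Then there is a continuous map
$\Phi:(\Sigma,\Sigma')\to(D_d^N,D_d^{N-1})$ whose restriction to $(K^N,K^{N-1})$
is homotopic to $\mu$ as a map of pairs.
\end{prop}

The bound on $\ve$ in this proposition does not depend on $\Sigma$ or $f$.

\begin{proof}
1) The inequality \eqref{f:approx} is an open condition on $u$. By Lemma
\ref{l:jacobian} and the bound on the dimension, there is a finite closed cover
$\{F_\beta\}$ of $\Sigma$, with each point in at most $2N+2$ sets, and there are
divisors $\nu_\beta$ such that $\nu_\beta$ has the properties in that lemma for
all $u\in f(F_\beta)$.

By the {\it approximants} at $\sigma\in\Sigma$ we mean the divisors $\nu_\beta$
with $\sigma\in F_\beta$, together with $\mu_x$ if $\sigma=x\in K^N$. All of them
satisfy \eqref{f:approx} for $u=f(\sigma)$. Let $Z(\sigma)$ be the union of their
supports, enlarged by all the points $x_\alpha$ if $\sigma=x\in K^N$. It has at
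most $M'=(2N+2)M+N$ elements. Since $F_\beta$ and $K^N$ are closed, an open set
containing $Z(\sigma_0)$ contains $Z(\sigma)$ for all $\sigma$ near $\sigma_0$.

\smallskip
2) Fix $\sigma_0$ and an approximant $\nu_0$ at $\sigma_0$. Apply Proposition
\ref{p:scale} to $f(\sigma_0)$, $\nu_0$ and $Z(\sigma_0)$, with $n=N-1$ if
$\sigma_0\in\Sigma'$ and $n=N$ otherwise. We get $r$ and $A$.

For $\sigma$ in a neighbourhood $O$ of $\sigma_0$, the discs $B(a,r)$ cover
$Z(\sigma)$, and every approximant $\nu$ at $\sigma$ satisfies
$\|\nu-\nu_0\|<3\ve^{1-\delta}<r$. Testing against the function
$\min(r,(2r-|z-a|)^+)$, we see that the integers $\nu(B(a,r))$ and
$\nu_0(B(a,r))$ are equal. If $\sigma_0\notin\Sigma'$, we choose $O$ disjoint
from $\Sigma'$.

Cover $\Sigma$ by finitely many such sets $O_i$, with data $(r_i,A_i)$, and let
$\{\lambda_i\}$ be a subordinate partition of unity. For $\sigma\in O_i$ and
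$z\in Z(\sigma)$ let $a_i(z)\in A_i$ be the centre of the disc containing $z$.
Put
$$
h_\sigma(z)=\sum_i\lambda_i(\sigma)\,a_i(z)\in\mathbf D .
$$
This is continuous on $\{(\sigma,z)\mid z\in Z(\sigma)\}$.

\smallskip
3) Call $i$ {\it active} at $\sigma$ if $\lambda_i(\sigma)>0$. Let $i$ be active,
and let $z,z'\in Z(\sigma)$. If $a_i(z)=a_i(z')$, then $|z-z'|<2r_i$. Otherwise
$|z-z'|>8r_i$, and
\begin{equation}\label{f:monotone}
\langle a_i(z)-a_i(z'),z-z'\rangle\geq|z-z'|\,(|z-z'|-2r_i)>0 .
\end{equation}
Let $k$ be an active index with the smallest radius. If $a_k(z)=a_k(z')$, then
$|z-z'|<2r_i$ for all active $i$. So $a_i(z)=a_i(z')$ for all of them, and
$h_\sigma(z)=h_\sigma(z')$. If $a_k(z)\neq a_k(z')$, then
$h_\sigma(z)\neq h_\sigma(z')$ by \eqref{f:monotone}. In other words, the fibres
of $h_\sigma$ are the non-empty intersections of $Z(\sigma)$ with the discs
$B(a,r_k)$, $a\in A_k$.

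By step 2, the divisor $\Phi(\sigma)=(h_\sigma)_*\nu$ is therefore the same for
all approximants $\nu$ at $\sigma$. Its weight is
$\sum_{a\in A_k}\nu(B(a,r_k))^2$. This is at most $N$, and at most $N-1$ if
$\sigma\in\Sigma'$. The map $\Phi$ is continuous on each $F_\beta$, and hence on
$\Sigma$.

\smallskip
4) For $x\in K^N$ move each $x_\alpha$ along the path
$(1-t)x_\alpha+t\,h_x(x_\alpha)$. Equal points remain equal. By
\eqref{f:monotone}, distinct points remain distinct while $t<1$. So the weight is
$w(x)$ for $t<1$, and at $t=1$ the divisor is $\Phi(x)$. This is the required
homotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:compare}]
Let $\xi\in H_*(K^N,K^{N-1})$ satisfy $\Gamma_*\xi=0$. Attach cells to
$(K^N,K^{N-1})$ so as to extend $\Gamma$ to a weak equivalence with
$(X^{N+\eta},X^{N-\eta})$. Since $\dim K^N\leq2N$, the class $\xi$ dies in a
finite subpair $(\Sigma,\Sigma')$ of dimension at most $2N+1$. Proposition
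\ref{p:recover} gives $\mu_*\xi=0$. Hence the rank of $\Gamma_*$ is at least that
of $\mu_*$, and we conclude by \eqref{f:onto}.
\end{proof}

\section{The Euler characteristics of the real divisors}

The aim of this section is Theorem \ref{t:euler}. The method is integration with
respect to the Euler characteristic \cite{Viro}. For the semialgebraic
triangulations used below see \cite{BCR}.

Let $Y$ be a semialgebraic set with a semialgebraic weight
$w:Y\to\zz_{\geq0}$. Put
$$
e(Y)=\sum_N\big(\chi(Y^N)-\chi(Y^{N-1})\big)y^N\in\zz[y].
$$
Here $\chi$ is the ordinary Euler characteristic, and the sets $Y^N$ need not be
open or closed. For $z\in Y$ define $e_z$ by the same formula, with $\chi(Y^N)$
replaced by the Euler characteristic of $\varinjlim H^*(U\cap Y^N)$, the limit
being over the neighbourhoods $U$ of $z$. In the integral $\int d\chi_c$ an open
$k$-cell has measure $(-1)^k$.

\begin{lemm}\label{l:calculus}
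1) If $Y_1\times Y_2$ has the weight $w_1+w_2$, then
$e(Y_1\times Y_2)=e(Y_1)e(Y_2)$.

2) If $Y$ is compact, then $e(Y)=\int_Ye_z\,d\chi_c(z)$.
\end{lemm}

\begin{proof}
1) Represent $Y_i$ as a union of open simplices on which $w_i$ is constant. Let
$K_i$ be the complex given by $(*)$, and let $\bar w_i$ be the function on $K_i$
which is affine on simplices and equals $w_i$ at the vertices. By $(*)$,
$$
e(Y_i)=\sum_{\tau\subset K_i}(-1)^{\dim\tau}y^{\max_\tau\bar w_i}.
$$
The complex given by $(*)$ for $Y_1\times Y_2$ is a triangulation of
$K_1\times K_2$ with the same vertices. The function $\bar w=\bar w_1+\bar w_2$
is affine on its simplices, and also on the cells $\tau_1\times\tau_2$. For
either decomposition, $\{\bar w\leq N\}$ deformation retracts onto the union of
the closed cells which it contains. Thus $(Y_1\times Y_2)^N$ is homotopy
equivalent to the union of the cells $\tau_1\times\tau_2$ with
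$\max_{\tau_1}\bar w_1+\max_{\tau_2}\bar w_2\leq N$. The formula follows.

2) Triangulate $Y$ so that $w$ is constant on open simplices. The Mayer--Vietoris
formula for the cover by open stars of vertices gives
$e(Y)=\sum_\tau(-1)^{\dim\tau}e(\operatorname{St}\tau)$. If $z$ lies in the open
simplex $\tau$, homotheties centred at $z$ shrink $\operatorname{St}\tau$ to
arbitrarily small neighbourhoods of $z$, preserving weights. Hence
$e(\operatorname{St}\tau)=e_z$.
\end{proof}

\begin{lemm}\label{l:cone}
Let $Y$ be $\PP_{p,q}$ or $\PP^\rr_{p,q}$, and let $k=p-q$. Then $e(Y)$ has
degree at most $k^2$ and takes the value $1$ at $y=1$. The polynomial
$\int_Ye_z\,d\chi_c$ is divisible by $y^{k^2}$.
\end{lemm}

\begin{proof}
Dilation of the roots makes $Y$ a cone. Its vertex $o$ has weight $k^2$, and its
base is the compact set $L$ of pairs whose largest root has modulus $1$. For
$N\geq k^2$ the set $Y^N$ is contractible, which proves the first assertion.

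We have $e_o=e(Y)$ and $Y\setminus\{o\}=L\times(0,\infty)$. So
$\int_Ye_z\,d\chi_c=e(Y)-e(L)$ by Lemma \ref{l:calculus}. For $N<k^2$ we have
$Y^N=L^N\times(0,\infty)$, so the coefficient of $y^N$ in this difference is
zero.
\end{proof}

Consider the series
$$
G=\sum_{p,q}e(\PP_{p,q})\,x_1^px_2^q,\qquad
G_\rr=\sum_{p,q}e(\PP^\rr_{p,q})\,x_1^px_2^q .
$$
Call a series {\it high} if each of its monomials $x_1^px_2^qy^N$ has
$N\geq(p-q)^2$. Similarly, a series in $x^{\pm1}$ and $y$ is {\it high} if each
of its monomials $x^ky^N$ has $N\geq k^2$, and {\it low} if each has $N\leq k^2$.

\begin{lemm}\label{l:high}
We have $e(\PP_{p,q})=y^{(p-q)^2}$, and the series
$G(x_1^2,x_2^2,y^2)/G_\rr$ is high.
\end{lemm}

\begin{proof}
A point $z\in\PP_{p,q}$ is a finite set of roots $a_i$, labelled by their
multiplicities $(p_i,q_i)\neq(0,0)$ in $P$ and $Q$. It has a basis of
neighbourhoods which are products over $i$. The $i$-th factor consists of the
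pairs in $\PP_{p_i,q_i}$ with roots in a small disc about $a_i$, and the weight
is additive. By dilation and Lemma \ref{l:calculus},
$e_z=\prod_ie(\PP_{p_i,q_i})$.

The space of $n$ distinct ordered points in $\cc$ has $\chi_c=1$ for $n\leq1$ and
$\chi_c=0$ for $n\geq2$. Summing over the number of roots, we obtain
$$
\sum_{p,q}x_1^px_2^q\int_{\PP_{p,q}}e_z\,d\chi_c=1+(G-1)=G .
$$
By Lemma \ref{l:cone}, the polynomial $e(\PP_{p,q})$ is thus divisible by
$y^{(p-q)^2}$. The first part of that lemma shows that it equals $y^{(p-q)^2}$.

In the real case a real root contributes the factor $e(\PP^\rr_{p_i,q_i})$ to
$e_z$. A pair of conjugate roots contributes $e(\PP_{p_i,q_i})$ evaluated at
$y^2$, and adds $(2p_i,2q_i)$ to the degrees. Increasing $n$-tuples of real
numbers form an open $n$-cell, and the upper half-plane is homeomorphic to $\cc$.
Therefore
\begin{align*}
\sum_{p,q}x_1^px_2^q\int_{\PP^\rr_{p,q}}e_z\,d\chi_c
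&=G(x_1^2,x_2^2,y^2)\sum_{n\geq0}(-1)^n(G_\rr-1)^n\\
&=G(x_1^2,x_2^2,y^2)/G_\rr .
\end{align*}
The left-hand side is high by Lemma \ref{l:cone}.
\end{proof}

Put $B_{k,N}=\chi(R_k^N)-\chi(R_k^{N-1})$, and
$$
B=\sum_{k\in\zz,\ N\geq0}B_{k,N}\,x^ky^N,\qquad
\Theta=\sum_{k\in\zz}x^{2k}y^{2k^2}.
$$

\begin{prop}\label{p:factor}
The series $B$ is the unique element of $1+y\,\zz[x^{\pm1}][[y]]$ such that

1) $B$ is low, and $\sum_NB_{k,N}=1$ for every $k$;

2) $\Theta/B$ is high.
\end{prop}

\begin{proof}
For $N\geq k^2$ the set $R_k^N$ contracts to $k\delta_0$ by dilation. This gives
1).

The coefficient of $y^N$ in $e(\PP^\rr_{p,q})$ vanishes if $|p-q|>N$. By Lemma
\ref{l:vietoris} it equals $B_{p-q,N}$ if $p+q\geq N$. It follows that
$(1-x_1x_2)G_\rr$ belongs to $1+y\,\zz[x_1,x_2][[y]]$. Under the substitution
$x_1=x$, $x_2=x^{-1}$ its coefficients telescope, and it becomes $B$. By Lemma
\ref{l:high},
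$$
\frac{1+\sum_{k\geq1}(x_1^{2k}+x_2^{2k})\,y^{2k^2}}{(1-x_1x_2)\,G_\rr}
=(1+x_1x_2)\,\frac{G(x_1^2,x_2^2,y^2)}{G_\rr},
$$
and the right-hand side is high. Making the same substitution in the left-hand
side, we get 2).

For uniqueness write $\Theta/B=\sum C_{k,N}x^ky^N$, and suppose that the
coefficients of both factors are known up to $y^{N-1}$. The product being
$\Theta$, the sums $B_{k,N}+C_{k,N}$ are then known. If $N\neq k^2$, one of the
two summands is zero. If $N=k^2$, then $B_{k,N}$ is determined by 1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:euler}]
Put $t=-y^2$ and
$$
A=\prod_{n\geq0}(1-xy\,t^n)(1-x^{-1}y\,t^n),\qquad
\Pi=\Theta/A=\sum_{k\in\zz}\Pi_k(y)\,x^k .
$$
The series $A$ is high. Indeed, a term which uses $a$ factors containing $x$ and
$b$ factors containing $x^{-1}$ has order at least $a^2+b^2\geq(a-b)^2$ in $y$.

Fix $0<|y|<1$. Then $\Pi$ is a meromorphic function of $x\in\cc\setminus\{0\}$,
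and $\sum\Pi_kx^k$ is its Laurent series in $|y|<|x|<|y|^{-1}$. The identities
$$
\Theta(tx)=\frac{\Theta(x)}{x^2y^2},\qquad
A(tx)=A(x)\,\frac{1+(xy)^{-1}}{1-xy}
$$
give
$$
(1-xy)\,\Pi(x)=xy\,(1+xy)\,\Pi(tx).
$$
This function is holomorphic in $|y|<|x|<|y|^{-3}$. We may therefore expand the
left-hand side in $|y|<|x|<|y|^{-1}$, expand the right-hand side in
$|y|^{-1}<|x|<|y|^{-3}$, and compare coefficients. The result is
$$
\Pi_{k+1}=y\,(1+t^k)\,\Pi_k+y^2\,t^{k-1}\,\Pi_{k-1}.
$$
Since $\Pi_{-k}=\Pi_k$, the case $k=0$ gives $\Pi_1=y\,\Pi_0$. Comparing with
\eqref{f:pell}, we find
$$
\Pi_k=\Pi_0\,y^{|k|}\,b_{|k|}(-y^2).
$$
The polynomial $y^{|k|}b_{|k|}(-y^2)$ has degree $k^2$ and equals $1$ at $y=1$.
Also $\Pi_0\in1+y\,\zz[[y]]$, so $\Pi_0A$ is high. Thus $\Pi/\Pi_0$ has both
properties in Proposition \ref{p:factor}, and $B=\Pi/\Pi_0$. In particular
$B_{d,d+2q}=(-1)^qb_{d,q}$.

Finally, apply $(*)$ to a triangulation which is invariant under conjugation and
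compatible with the weight. By the Hopf trace formula, the Lefschetz number of
conjugation on $H_*(D_d^N,D_d^{N-1})$ is the Euler characteristic $B_{d,N}$ of
the fixed pair. Conjugation is an involution, so this number is at most
$\dim H_*(D_d^N,D_d^{N-1})$ in absolute value.
\end{proof}

\section{Generic data}

It remains to prove Theorem \ref{t:main}. The functional $E_\ve$ is smooth and
satisfies the Palais--Smale condition on $X$, because it is coercive and the
embedding $H^1\subset L^4$ is compact. If it has finitely many critical points,
the Morse inequalities \cite[Chapter I]{Chang} bound
$\dim H_*(X^{N+\eta},X^{N-\eta})$ by the sum of the multiplicities of those with
energy in $[\pi(N-\eta)\ell,\pi(N+\eta)\ell]$. These intervals are disjoint for
$N=d,d+2,\dots,d^2$. Assertion 1) now follows from Theorems \ref{t:compare} and
\ref{t:euler}.

For assertion 2) we vary the boundary, as in \cite{ST} and \cite{Henry}. Every
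solution is smooth up to the boundary, and satisfies $|u|\leq1$ by the maximum
principle. By elliptic estimates the solutions form a compact set, locally
uniformly in $\ve$ and in the datum.

\begin{prop}\label{p:generic}
For fixed $\ve>0$, the data for which all solutions are non-degenerate form an
open dense set.
\end{prop}

\begin{proof}
Openness follows from compactness. To prove density, let $V$ be a smooth
compactly supported vector field on $\cc$ and $h$ a smooth real function. Put
$\phi_t=\operatorname{id}+tV$. For small $t$, the map
$u\mapsto(e^{ith}u)\circ\phi_t^{-1}$ identifies $X$ with the corresponding space
for a nearby datum. Let $\mathcal E(t,u)$ be the energy transported to $X$; it is
smooth in $(t,u)$.

Let $u$ be a solution at $t=0$, let $L$ be the linearization of \eqref{f:gl} at
$u$, and let $v$ satisfy $Lv=0$ and $v|_{\partial\Omega}=0$. Put
$\dot u=ihu-(V\cdot\nabla)u$, and write $\partial_n$ for the outer normal
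derivative. Since $u$ solves the equation, Green's formula gives
\begin{equation}\label{f:pairing}
\partial_tD_u\mathcal E(0,u)\,v=\int_\Omega\langle L\dot u,v\rangle
=\int_{\partial\Omega}\langle\dot u,\partial_nv\rangle .
\end{equation}
Suppose that this vanishes for all $V$ and $h$. Then $\partial_nv$ is orthogonal
to both $iu$ and $\partial_nu$ along $\partial\Omega$. The function
$\psi=1-|u|^2$ is non-negative, vanishes on $\partial\Omega$, and satisfies
$$
-\Delta\psi+2\ve^{-2}|u|^2\psi=2|\nabla u|^2\not\equiv0 .
$$
Hopf's lemma gives $\langle u,\partial_nu\rangle>0$, so $iu$ and $\partial_nu$
are linearly independent. Hence $\partial_nv=0$ on $\partial\Omega$, and $v=0$ by
unique continuation.

The Hessian is a symmetric Fredholm operator and the set of solutions is compact.
So we can choose finitely many pairs $(V_j,h_j)$ such that, for the resulting
family with parameter $t\in\rr^m$, the differential of
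$(t,u)\mapsto D_u\mathcal E(t,u)$ is surjective at all zeros with $t$ small.
These zeros form an $m$-dimensional manifold. By Sard's theorem its projection to
$\rr^m$ has regular values arbitrarily close to $0$. At a regular value all
solutions are non-degenerate.
\end{proof}

By Baire's theorem there is a residual set of data for which all solutions are
non-degenerate at every rational $\ve$. Fix such a datum, and let $\mathcal Z$ be
the set of pairs $(\ve,u)$ in which $u$ is a degenerate solution. The energy is a
polynomial in $u$ and $\ve^{-2}$. By the Lyapunov--Schmidt reduction,
$\mathcal Z$ is locally a finite-dimensional real analytic set, so it is locally
connected. The function $\ve$ takes no rational value on $\mathcal Z$, and is
therefore locally constant. It is also proper. Hence its image $\mathcal S$ is
closed and discrete in $(0,\infty)$. For $\ve\notin\mathcal S$ there are finitely
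many solutions, each of multiplicity $1$, and assertion 2) follows from
assertion 1). \qed

\begin{rema}
The first two steps of the filtration illustrate the role of the higher weights.
The space $D_d^d$ is the configuration space used in \cite{AB} and \cite{ZZ}. For
$d\geq2$ it accounts only for the constant term $b_{d,0}=2$. The space
$D_d^{d+2}$ allows either one double vortex or one vortex of degree $-1$. The two
possibilities are linked, since three positive vortices and a negative one can
merge into a double vortex without any change of weight.
\end{rema}

\begin{rema}
For a special datum, solutions counted by the same coefficient $b_{d,q}$ may
coincide, and our argument then separates only those with different values of
$q$. We do not know whether the number of distinct solutions is exponential in
$d$ for every datum, or whether genericity can be achieved by varying $g$ alone.
\end{rema}

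\end{document}
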